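\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\se}{\mathsf{e}}
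\newcommand{\st}{\mathsf{t}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Wi}{W^{\mathrm{inst}}}
\newcommand{\Wp}{W^{\mathrm{pert}}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}
\title[Lax matrices, difference opers and instantons]
{Lax matrices, difference opers and instantons: the Nekrasov-Shatashvili limit of ADE quiver gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the difference version of the Nekrasov-Rosly-Shatashvili conjecture for all four-dimensional
$\CN=2$ quiver gauge theories of type ADE that are conformal or asymptotically free, with arbitrary ranks
and fundamental matter. We show that the Nekrasov-Shatashvili limit $W$ of the partition function exists
and converges at weak coupling, and that $W$ is the generating function of the variety of difference opers
in Darboux coordinates on their monodromy data. The key observation is that a monodromy coordinate and a
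derivative of $W$ both equal the normalized expected number of very long columns in a random Young diagram.
In type $A$, we prove that the same limit gives the perturbative spectrum of all the transfer matrices
of the rational Lax matrices $T_D(z)$ of Frassek, Pestun and Tsymbaliuk.
\end{abstract}
\maketitle
\tableofcontents


\section{Introduction}

\subsection{Summary}
\

Let $\fg$ be a simply-laced simple Lie algebra with Dynkin diagram $I$, and let $G$ be the
simply-connected group of $\fg$. Positive integers $N_i$ and monic polynomials $Z_i(u)$, $i\in I$,
define a four-dimensional $\CN=2$ gauge theory. Its gauge group is $\prod_i U(N_i)$, and the roots of $Z_i$
are the masses of the fundamental multiplets at the node $i$. We assume throughout that the theory is
conformal or asymptotically free:
\begin{equation}\label{mu}
  \mu_i:=2N_i-\sum_{j\sim i}N_j-\deg Z_i\geq 0 \quad \mathrm{for\ all}\ i\in I.
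\end{equation}
The Seiberg-Witten integrable system of this theory lives on a moduli space of multiplicative $G$-Higgs
fields on $\BP^1$~\cite{np,ep}. In type $A$, Frassek, Pestun and Tsymbaliuk~\cite{fpt} quantized it by
rational Lax matrices $T_D(z)$ whose entries are difference operators, and they constructed trigonometric
counterparts of these matrices. They did not treat the spectrum of the resulting commuting Hamiltonians.

The gauge theory predicts an answer. Let $\CZ(a,\fq;\ve)$ be the instanton partition function~\cite{n1},
with Coulomb parameters $a=(a_s)$, couplings $\fq=(\fq_i)$, and equivariant parameters $(1,\ve)$.
Nekrasov and Shatashvili~\cite{ns} conjectured that
\begin{equation*}
  \Wi(a,\fq):=\lim_{\ve\to 0}\ve\log\CZ(a,\fq;\ve)
\end{equation*}
exists and governs the spectrum of the quantized system. Nekrasov, Rosly and Shatashvili~\cite{nrs}
proposed a geometric meaning for $W=\Wp+\Wi$, where $\Wp$ is the explicit perturbative term. It should be
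the generating function of the variety of opers, in suitable Darboux coordinates on the space of
monodromy data. Their proposal concerns Hitchin systems. For quiver theories the opers are
difference operators~\cite{nps,ep}, and this is the case that we settle.

In the following statements $a$ is \emph{non-resonant} (Section~\ref{ssec measure}), and
``small'' means smaller than a constant that is locally uniform in $a$.

\medskip
\noindent
\textbf{Theorem A.}
\emph{The limit $\Wi$ exists and converges for small $\fq$. Expectation values of observables
have limits, given by evaluation at a single limit shape.}

\medskip
\noindent
\textbf{Theorem B.}
\emph{For small $\fq$ with all $\fq_i\neq0$, the limit shape defines a difference $G$-oper with polynomial
coefficients, and the $a_s$ are local coordinates on the space of such opers. The monodromy coordinates of
this oper are $(a_s,b_s)$, where}
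\begin{equation*}
  b_s=\exp\left(-\partial W/\partial a_s\right).
\end{equation*}

\noindent
\textbf{Theorem C.}
\emph{Let $\fg=\mathfrak{sl}_n$. In the weight module with parameters $a$, the perturbative joint eigenvalues
of the transfer matrices of $T_D(z)$ are the fundamental $q$-characters evaluated at the limit shape.}
\medskip

The precise statements are Theorems~\ref{thm limit} and~\ref{thm convergence},
Theorems~\ref{thm oper} and~\ref{thm NRS}, and Theorem~\ref{thm spectrum}.
The monodromy coordinates are the poles and normalized residues of certain periodic functions.
In type $A$ they agree, up to an elementary canonical transformation, with the Darboux coordinates of
the classical \emph{trigonometric} Lax matrices of~\cite{fpt}, see Remark~\ref{rem trig}.
Thus $W$ connects the spectrum of the first family of Lax matrices to the coordinates on the second.

The proof of Theorem B computes one quantity in two ways. Let $\xi^*_{s,K}$ be the rescaled expected number
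of columns of height $K$ in the $s$-th Young diagram. Adding a very long column to a diagram has the
same effect on its weight as the shift $a_s\mapsto a_s+\ve$. Hence the asymptotics of $\xi^*_{s,K}$
as $K\to\infty$ computes $\partial W/\partial a_s$. On the other hand, $\xi^*_{s,K}$ measures how far two
consecutive zeros of a solution of the oper are from being at distance $1$. Its asymptotics
therefore computes a connection coefficient.

Let us describe the earlier work. The Bethe equations for the limit shape, and the resulting difference
equations, were obtained by saddle point arguments in~\cite{p,fmpr}, and for all ADE quivers by Nekrasov,
Pestun and Shatashvili~\cite{nps}. Truncations of these equations were related to finite spin chains
in~\cite{dhl}. For the pure $U(N)$ theory, the link with the periodic Toda chain goes back to~\cite{be}.
Kozlowski and Teschner~\cite{kt} derived the Toda quantization conditions from the integral equation
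of~\cite{ns}, and Meneghelli and Yang~\cite{my} connected that equation to the instanton sum by a Mayer
expansion. This is the closest precedent for Theorem B. Jeong and Nekrasov~\cite{jn} used surface defects
to treat differential opers on the four-punctured sphere. Surface defects were also used in~\cite{nt,jln}
to construct eigenfunctions for a single gauge node. To our knowledge, Theorems B and C, and
the convergence in Theorem A, were not known for general quivers.

Several of our tools have known sources. The recursion behind Theorem A is a form of Nekrasov's
Dyson-Schwinger equations~\cite{n2}. The normal form of opers is that of~\cite{st,ss}. Reading a connection
coefficient from the asymptotics of a sequence is an old idea, applied to Heun equations in~\cite{ln}.

We also note the limits of our results. Theorem C concerns formal eigenvectors in a weight module,
and only type $A$. We do not construct a Hilbert space, and we make no claim about $L^2$-spectra.

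\subsection{Outline of the paper}
\

$\bullet$
In Section~\ref{sec limit}, we compute how the instanton weight changes when a column is added,
see Lemma~\ref{lem column}. We deduce Theorem A, and we express $\partial\Wi/\partial a_s$
through long columns in Proposition~\ref{prop long}.

$\bullet$
In Section~\ref{sec opers}, we construct an oper from the limit shape, define its monodromy coordinates,
and prove Theorem B.

$\bullet$
In Section~\ref{sec lax}, we prove Theorem C. The eigenvalues are determined by the zeros of the transfer
matrices attached to long rectangular Young diagrams, see Lemma~\ref{lem rectangle}.


\section{The Nekrasov-Shatashvili limit}\label{sec limit}

\subsection{The instanton measure}\label{ssec measure}
\

Fix an orientation of $I$. Let $S$ be the set of pairs $s=(i,r)$ with $i\in I$ and $1\leq r\leq N_i$.
We write $s\in i$ if $s=(i,r)$. We write $s\sim s'$ (resp.\ $s\to s'$) if the corresponding nodes are joined by an edge
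(resp.\ an arrow). We call $a\in\BC^S$ \emph{non-resonant} if $\frac12\BZ$ contains none of the numbers
$a_s-a_{s'}$ with $s\neq s'$, and none of the numbers $a_s-m$ with $m$ a root of some $Z_j$.
We always assume this. Set
\begin{equation*}
  A_i(u):=\prod_{s\in i}(u-a_s),\qquad \ve_+:=1+\ve.
\end{equation*}

The box $(k,j)$ of a Young diagram lies in row $k$ and column $j$. Its content is $c=k-1+\ve(j-1)$.
The Nekrasov factor of two diagrams has two standard expressions, cf.~\cite[Theorem 2.11]{ny}:
\begin{align}
  \CN_{\lambda\nu}(t)
  &=\prod_{(k,j)\in\lambda}\big(t+\lambda^t_j-k+1-\ve(\nu_k-j)\big)
    \prod_{(k,j)\in\nu}\big(t-\nu^t_j+k+\ve(\lambda_k-j+1)\big)\label{N arm}\\
  &=\prod_{c}(t+c+\ve_+)\prod_{c'}(t-c')
    \prod_{c,c'}\frac{(t+c-c'+1)(t+c-c'+\ve)}{(t+c-c')(t+c-c'+\ve_+)}.\label{N box}
\end{align}
Here $c$ and $c'$ run over the contents of the boxes of $\lambda$ and $\nu$.
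The weight of a collection of diagrams $\bl=(\lambda^s)_{s\in S}$ is
\begin{equation}\label{weight}
  w(\bl):=\prod_{i}\prod_{s\in i}\prod_{c\ \mathrm{in}\ \lambda^s}
  \Big(\varsigma_i\fq_iZ_i\big(a_s+c+\tfrac{\ve_+}{2}\big)\Big)\cdot
  \frac{\prod_{s\to s'}\CN_{\lambda^s\lambda^{s'}}(a_s-a_{s'}-\frac{\ve_+}{2})}
       {\prod_i\prod_{s,s'\in i}\CN_{\lambda^s\lambda^{s'}}(a_s-a_{s'})},
\end{equation}
where $\varsigma_i:=(-1)^{N_i+\sum_{j\to i}N_j}$ is a convenient sign. Since $I$ is a tree, the bifundamental masses
have been absorbed into the $a_s$. The instanton partition function is $\CZ:=\sum_{\bl}w(\bl)$,
a formal power series in $\fq$.

\subsection{Adding a box and adding a column}
\

Introduce variables $\xi_{s,k}$ for $s\in S$ and $k\geq1$, and put
\begin{equation}\label{def Y}
  x_{s,l}:=a_s+l+\sum_{k>l}\xi_{s,k}\quad (l\geq0),\qquad
  Y_i(u):=\prod_{s\in i}\Big((u-x_{s,0})\prod_{k\geq1}\frac{u-x_{s,k}}{u-x_{s,k-1}-1}\Big).
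\end{equation}
The $k$-th fraction equals $1+\xi_{s,k}/(u-x_{s,k-1}-1)$. For $s\in i$, let $\hat Y_{s,l}(u)$ be $Y_i(u)$ with
one factor omitted: the $l$-th fraction of $s$ if $l\geq1$, and $u-x_{s,0}$ if $l=0$. Define
\begin{equation}\label{def B}
  B_{s,l}(\xi,\ve):=\ve_+\,
  \frac{Z_i(x_{s,l}+\frac{\ve_+}{2})\prod_{j\sim i}Y_j(x_{s,l}+\frac{\ve_+}{2})}
       {\hat Y_{s,l}(x_{s,l})\,\hat Y_{s,l+1}(x_{s,l}+\ve_+)},\qquad
  C_{s,k}(\xi,\ve):=\prod_{l=0}^{k-1}B_{s,l}(\xi+\ve\delta_{s,l},\ve).
\end{equation}
Here $\xi+\ve\delta_{s,l}$ means that $\xi_{s,l}$ is increased by $\ve$, and $\delta_{s,0}:=0$.
Let $\CP$ be the ring of formal power series in $\ve$ and all the $\xi_{s,k}$.
By non-resonance, $B_{s,l}$ and $C_{s,k}$ are units of $\CP$.

Let $n_{s,k}:=\lambda^s_k-\lambda^s_{k+1}$ be the number of columns of height $k$ in $\lambda^s$.
We regard $f\in\CP$ as an \emph{observable}, with value $f(\ve n,\ve)\in\BC[[\ve]]$ at $\bl$.
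A series is determined by these values, as one sees degree by degree. We set
\begin{equation*}
  \langle f\rangle:=\CZ^{-1}\sum_{\bl}w(\bl)f(\ve n,\ve)\in\BC((\ve))[[\fq]].
\end{equation*}
Let $\bl+1^k_s$ be obtained from $\bl$ by adding a column of height $k$ to $\lambda^s$.

\begin{Lem}\label{lem column}
For $s\in i$, we have $\ve(n_{s,k}+1)\,w(\bl+1^k_s)=-\fq_i^k\,C_{s,k}(\ve n,\ve)\,w(\bl)$.
\end{Lem}

\begin{proof}
Put $y_\nu(u):=u\prod_{c'}\frac{(u-c'-1)(u-c'-\ve)}{(u-c')(u-c'-\ve_+)}$.
Telescoping along the rows gives $Y_i(u)=\prod_{s\in i}y_{\lambda^s}(u-a_s)$ at $\xi=\ve n$.
By~\eqref{N box}, adding a box of content $c$ to $\lambda$ multiplies $\CN_{\lambda\nu}(t)$ by $y_\nu(t+c+\ve_+)$.
Adding it to $\nu$ multiplies $\CN_{\lambda\nu}(t)$ by $-y_\lambda(c-t)$. Applying both rules and letting $t\to0$,
we find that $\CN_{\lambda\lambda}(0)$ is multiplied by $\frac{\ve}{\ve_+}y'_\lambda(c)y_\lambda(c+\ve_+)$.

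Suppose that a box can be added to row $l+1$ of $\lambda^s$. Then $a_s+c=x_{s,l}=:x$, and $w(\bl)$ is multiplied by
\begin{equation*}
  -\frac{\ve_+}{\ve}\cdot
  \frac{\fq_iZ_i(x+\frac{\ve_+}{2})\prod_{j\sim i}Y_j(x+\frac{\ve_+}{2})}{Y_i'(x)\,Y_i(x+\ve_+)}
  =\frac{\xi_{s,l}}{\xi_{s,l+1}+\ve}\,\fq_iB_{s,l}(\xi,\ve),\qquad \mathrm{where}\ \xi_{s,0}:=-1.
\end{equation*}
We used $Y_i'(x)=-\hat Y_{s,l}(x)/\xi_{s,l}$ and $Y_i(x+\ve_+)=\ve^{-1}(\xi_{s,l+1}+\ve)\hat Y_{s,l+1}(x+\ve_+)$.
Now add boxes to the rows $1,\ldots,k$ in this order. Before the step in row $l+1$, the variables have the value
$\ve n+\ve\delta_{s,l}$. The prefactors therefore telescope to $-1/(\ve n_{s,k}+\ve)$.
\end{proof}

\subsection{Existence and convergence of the limit}
\

The equations
\begin{equation}\label{fixed}
  \xi_{s,k}=-\fq_i^k\,C_{s,k}(\xi,0)\qquad (s\in i,\ k\geq1)
\end{equation}
have a unique solution $\xi^*$ in power series in $\fq$ without constant term, found by iteration.
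It satisfies $\xi^*_{s,k}=O(\fq_i^k)$. We call $\xi^*$ the \emph{limit shape}.

\begin{Thm}\label{thm limit}
For every $f\in\CP$, the series $\langle f\rangle$ is regular at $\ve=0$, and its value there is $f(\xi^*,0)$.
The series $\ve\log\CZ$ is also regular at $\ve=0$, and its value $\Wi$ satisfies
\begin{equation}\label{matone}
  \fq_i\frac{\partial\Wi}{\partial\fq_i}=\sum_{s\in i}\sum_{k\geq1}k\,\xi^*_{s,k}.
\end{equation}
\end{Thm}

\begin{proof}
Lemma~\ref{lem column} gives, for any $g\in\CP$,
\begin{equation}\label{DS}
  \langle\xi_{s,k}\,g\rangle=-\fq_i^k\,\big\langle C_{s,k}(\xi,\ve)\,g(\xi+\ve\delta_{s,k},\ve)\big\rangle.
\end{equation}
Any $f\in\CP$ can be written as $f(0,\ve)+\sum_{s,k}\xi_{s,k}g_{s,k}$, and only finitely many terms contribute
to a given degree in $\fq$. So~\eqref{DS} computes $\langle f\rangle$ by induction on this degree, and no negative
powers of $\ve$ appear. At $\ve=0$ the same recursion is satisfied by $f\mapsto f(\xi^*,0)$, due to~\eqref{fixed}.
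This proves the first claim. The second follows from
$\fq_i\partial_{\fq_i}(\ve\log\CZ)=\langle\sum_{s\in i}\sum_kk\,\xi_{s,k}\rangle$.
\end{proof}

The recursion also shows that the coefficients of $\ve\log\CZ$, expanded in $\fq$ and $\ve$,
are rational functions of $a$, regular at all non-resonant points.

Choose $\eta>0$ so that the closed discs of radius $2\eta$ around the points of $\bigcup_s(a_s+\frac12\BZ)$ are
disjoint and contain no root of any $Z_j$. Let $\Omega$ be the complement of the open discs of radius $\eta$
around the same points. Consider the Banach space with norm $\|\xi\|:=\sum_{s,k}2^k|\xi_{s,k}|$.

On a small ball in this space, and for $u$ at distance at least $\eta$ from $\bigcup_{s\in i}(a_s+\BZ)$, we have
\begin{equation}\label{estimate Y}
  Y_i(u)=A_i(u)\Big(1+O\Big(\frac{\|\xi\|}{1+|u|^2}\Big)\Big).
\end{equation}
Indeed, $\frac{u-x_{s,0}}{u-a_s}=1-\sum_k\frac{\xi_{s,k}}{u-a_s}$. For $k\leq|u|/2$, the $k$-th term here cancels the
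leading term of the $k$-th fraction in~\eqref{def Y}, up to $O(k|\xi_{s,k}|/|u|^2)$. The terms with $k>|u|/2$ are
exponentially small. The same estimate holds for $\hat Y_{s,l}$, $l\geq1$, in the disc around $a_s+l$. Hence
\begin{equation}\label{estimate B}
  \frac{B_{s,l}(\xi,0)}{B_{s,l}(0,0)}=1+O\Big(\frac{\|\xi\|}{1+l^2}\Big),\qquad
  0\neq B_{s,l}(0,0)=O\big((1+l)^{-\mu_i}\big).
\end{equation}
By~\eqref{mu}, the $B_{s,l}(\xi,0)$ are bounded uniformly in $l$. Define
\begin{equation*}
  \rho_i(u):=\frac{\fq_iZ_i(u)\prod_{j\sim i}Y_j(u)}{Y_i(u-\frac12)\,Y_i(u+\frac12)}.
\end{equation*}

\begin{Thm}\label{thm convergence}
The series $\xi^*$ and $\Wi$ converge for small $\fq$ and are holomorphic in $(a,\fq)$.
If moreover all $\fq_i\neq0$, then at $\xi=\xi^*$:

\noindent
(a) the numbers $x_{s,l}$ are pairwise distinct modulo $\frac12\BZ$;

\noindent
(b) they satisfy the Bethe equations $\rho_i(x_{s,l}+\frac12)=-1$ for $s\in i$ and $l\geq0$.
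\end{Thm}

\begin{proof}
By~\eqref{estimate B}, the right-hand side of~\eqref{fixed} is a holomorphic map to our Banach space
for small $\xi$ and $\fq$. It vanishes at $\fq=0$. The implicit function theorem gives a holomorphic solution,
whose Taylor series must be $\xi^*$. Then $\Wi$ converges by~\eqref{matone}.

The equations~\eqref{fixed} say that $\xi_{s,l+1}=\fq_iB_{s,l}(\xi,0)\,\xi_{s,l}$ for $l\geq0$, with $\xi_{s,0}=-1$.
Hence $0<|\xi_{s,l+1}|\leq\frac13|\xi_{s,l}|$, so that no sum $\xi_{s,l+1}+\ldots+\xi_{s,l'}$ vanishes.
Together with non-resonance, this gives~(a). Finally, \eqref{def Y} and~\eqref{def B} give
$\rho_i(x_{s,l}+\frac12)=-\fq_iB_{s,l}(\xi,0)\,\xi_{s,l}/\xi_{s,l+1}$, which proves~(b).
\end{proof}

\subsection{Adding a long column}
\

Let $\vartheta_{s,K}:=-\fq_i^KC_{s,K}(0,0)$ be the leading term of $\xi^*_{s,K}$.

\begin{Prop}\label{prop long}
For small $\fq$, we have
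$\displaystyle\lim_{K\to\infty}\xi^*_{s,K}/\vartheta_{s,K}=\exp\big(\partial\Wi/\partial a_s\big)$.
\end{Prop}

\begin{proof}
The ratio equals $\prod_{l<K}B_{s,l}(\xi^*,0)/B_{s,l}(0,0)$. By~\eqref{estimate B}, it converges uniformly in $\fq$.
It therefore suffices to compute the limit of each Taylor coefficient.

Let $\lambda,\nu$ have at most $K$ rows, and let $\lambda^+$ be $\lambda$ with a column of height $K$ added.
Separating the first column of $\lambda^+$ in~\eqref{N arm}, we obtain
\begin{align*}
  \CN_{\lambda^+\nu}(t)&=\CN_{\lambda\nu}(t+\ve)\prod_{k=1}^K\big(t+K-k+\ve_+-\ve\nu_k\big),\\
  \CN_{\nu\lambda^+}(t)&=\CN_{\nu\lambda}(t-\ve)\prod_{k=1}^K\big(t-K+k+\ve\nu_k\big).
\end{align*}
Applying both identities expresses $\CN_{\lambda^+\lambda^+}(0)$ as $\CN_{\lambda\lambda}(0)$ times two such products.
The boxes of $\lambda^+$ outside the first column have the contents of the boxes of $\lambda$, shifted by $\ve$.

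Let $H(\bl)$ be the ratio of the weight of $\bl$ with $a_s$ replaced by $a_s+\ve$ to the original weight $w(\bl)$.
Fix $d<K$, and let all the diagrams of $\bl$ have at most $d$ rows. Lemma~\ref{lem column} and the above give
\begin{equation}\label{long}
  \frac{C_{s,K}(\ve n,\ve)}{C_{s,K}(0,\ve)}=\frac{w(\bl+1^K_s)}{w(\bl)\,w(\emptyset+1^K_s)}=H(\bl)\cdot\Pi_K.
\end{equation}
Here $\Pi_K$ is a product of factors
\begin{equation*}
  \Big(1+\frac{\ve\lambda^{s'}_k}{\pm K+\mathrm{const}+O(\ve)}\Big)^{\pm1},\qquad k\leq d,
\end{equation*}
whose number does not depend on $K$, and whose denominators do not vanish at $\ve=0$.
Since $\ve\lambda^{s'}_k=\sum_{k'\geq k}\xi_{s',k'}$, the product $\Pi_K$ is a power series in $\ve$ and the
$\xi_{s',k}$ with $k\leq d$. It tends to $1$ coefficientwise as $K\to\infty$.

By~\eqref{long}, $H$ is given by a power series on the diagrams with at most $d$ rows.
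These series are unique, so they define an element $H\in\CP$. By construction,
$\langle H\rangle=\CZ|_{a_s\mapsto a_s+\ve}/\CZ$. Theorem~\ref{thm limit} now gives
\begin{equation*}
  H(\xi^*,0)=\exp(\partial\Wi/\partial a_s).
\end{equation*}
Finally, set $\ve=0$ and $\xi=\xi^*$ in~\eqref{long}, working modulo terms of degree $>d$ in $\fq$.
This is allowed because $\xi^*_{s',k}=O(\fq^k)$. The left-hand side becomes $\xi^*_{s,K}/\vartheta_{s,K}$,
and the right-hand side tends to $H(\xi^*,0)$. This completes our proof of Proposition~\ref{prop long}.
\end{proof}

From now on, $x_{s,l}$, $Y_i$ and $\rho_i$ are evaluated at the limit shape.


\section{Difference opers and their monodromy}\label{sec opers}

In this section $\fq$ is small, all $\fq_i$ are nonzero, and we fix their logarithms.

\subsection{Difference opers}
\

Let $V_j$ be the fundamental representations of $G$, with highest weight vectors $\bv_j$ and dual covectors $\bv_j^*$.
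Let $\kappa_i(c)$ act on the subspace of $V_j$ of weight $\omega_j-\sum_k\beta_k\alpha_k$ by $c^{\beta_i}$.
Let $\hat G\subset\prod_jGL(V_j)$ be the reductive group generated by $G$ and all $\kappa_i(c)$, $c\in\BC^\times$.
It has characters $\det_i$, trivial on $G$, with $\det_i\kappa_j(c)=c^{\delta_{ij}}$.
Let $\hat T$ be its maximal torus, and $U_\pm$ its upper and lower unipotent subgroups.

Let $\varphi_i\colon SL_2\to G$ be the root homomorphisms, and let $\se_i(t):=\exp(te_i)$.
For $g\in\hat G$, let $\Delta_i(g)$ and $\tilde\Delta_i(g)$ be the coefficients of $\bv_i$ and $f_i\bv_i$ in $g\bv_i$. Define
\begin{equation*}
  L_i(t,c):=\kappa_i(c)\,\varphi_i\begin{pmatrix}t&-1\\1&0\end{pmatrix},\qquad
  M_i(y,c):=\kappa_i(c)\,\varphi_i\begin{pmatrix}y&0\\1&y^{-1}\end{pmatrix}=L_i(y,c)\,\se_i(y^{-1}).
\end{equation*}
Note that $\kappa_i$ commutes with $\varphi_j$ for $j\neq i$, and that
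\begin{equation}\label{commute}
  \se_i(b)\,L_i(t,c)=L_i(t+cb,c),\qquad
  \se_i(b)\,M_j(y,c)=M_j(y,c)\,\se_i(by)\quad \mathrm{for}\ j\sim i.
\end{equation}

Split $I=I_0\sqcup I_1$ so that every edge joins $I_0$ to $I_1$. For $\iota\in\BZ/2$, write $\iota':=\iota+1$ and
\begin{equation*}
  \bL_\iota(t,c):=\prod_{i\in I_\iota}L_i(t_i,c_i),\qquad \bM_\iota(y,c):=\prod_{i\in I_\iota}M_i(y_i,c_i).
\end{equation*}
The factors in each product commute. Finally, let $c_i(u):=\fq_iZ_i(u-\frac12)$.

\begin{Def}
An \emph{oper} is a collection of polynomials $t_i(u)$ of degrees $N_i$. A \emph{solution} of the oper is a pair
of meromorphic $\hat G$-valued functions $\Psi_0,\Psi_1$ such that
\begin{equation}\label{oper}
  \Psi_\iota(u)=\Psi_{\iota'}(u-\tfrac12)\,\bL_\iota\big(t(u),c(u)\big)\qquad(\iota\in\BZ/2).
\end{equation}
\end{Def}

Eliminating $\Psi_1$ gives a first order difference equation for $\Psi_0$, in Steinberg's normal form.
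For $\fg=\mathfrak{sl}_2$, the entries of the first column satisfy Baxter's equation
$Q(u)+c(u)Q(u-2)=t(u)Q(u-1)$.

We need the following version of Steinberg's lemma~\cite{st,ss}. Let $h$ be the Coxeter number.

\begin{Lem}\label{lem steinberg}
Let $\BK\supset\BC$ be a field. For $p\in\BZ$, let $g_p=\bL_p(y^{(p)},c^{(p)})\,n_p$, where $n_p\in U_+(\BK)$,
$y_i^{(p)}\in\BK$ and $c_i^{(p)}\in\BK^\times$. Then there are unique $\gamma_p\in U_+(\BK)$ and $t_i^{(p)}\in\BK$ such that
\begin{equation*}
  \gamma_{p-1}\,g_p=\bL_p(t^{(p)},c^{(p)})\,\gamma_p\qquad(p\in\BZ).
\end{equation*}
They are universal polynomials in $y^{(p')},c^{(p')},n_{p'}$ with $p-h\leq p'\leq p$,
and $t_i^{(p)}-y_i^{(p)}$ is divisible by $c_i^{(p)}$.
\end{Lem}

\begin{proof}
Write $\gamma\in U_+$ as $\se_i(b)\gamma'$, where $\gamma'$ is in the unipotent radical of the $i$-th minimal parabolic.
This radical is normalized by $\varphi_i(SL_2)$, and $\kappa_i(c)^{-1}\gamma'\kappa_i(c)$ is polynomial in $c$.
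By~\eqref{commute}, $\gamma L_i(y,c)=L_i(y+cb,c)\gamma''$ with $\gamma''\in U_+$ polynomial in $\gamma,y,c$.
This factorization is unique by the Bruhat decomposition. Hence $\gamma_{p-1}$ determines $t^{(p)}$ and $\gamma_p$
by polynomial formulas.

It remains to check that $\gamma_p$ does not depend on $\gamma_{p-h}$. Any $h$ consecutive half-steps spell a reduced
word of the longest element $w_0$. So a product of $h$ consecutive matrices $\bL$ lies in $U_+\dot w_0\hat T$.
Thus $\gamma_p$ is the right $U_+$-factor of $\gamma_{p-h}g_{p-h+1}\cdots g_p$ in the cell $U_+\dot w_0\hat TU_+$.
This factor is unchanged by left multiplication by $U_+$.
\end{proof}

By uniqueness, the $t^{(p)}$ do not change under gauge transformations $g_p\mapsto\beta_{p-1}g_p\beta_p^{-1}$
with $\beta_p\in U_+(\BK)$.

\subsection{The oper of the limit shape}
\

Apply Lemma~\ref{lem steinberg} to the lower triangular matrices $\bM_\iota(u):=\bM_\iota(Y(u),c(u))$,
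over the field of meromorphic functions. We obtain meromorphic $t_i(u)$ and $\gamma_\iota(u)\in U_+$ with
\begin{equation}\label{gauge}
  \gamma_{\iota'}(u-\tfrac12)\,\bM_\iota(u)=\bL_\iota\big(t(u),c(u)\big)\,\gamma_\iota(u).
\end{equation}

\begin{Thm}\label{thm oper}
The functions $t_i(u)$ are polynomials of degrees $N_i$, whose leading coefficients do not depend on $a$.
The map $a\mapsto(t_i)$ is a local isomorphism to the affine space of opers with these leading coefficients.
\end{Thm}

\begin{proof}
The zeros of $Y_i$ are the $x_{s,l}$ with $s\in i$, and its poles are the $x_{s,l}+1$.
So $t_j$ can only have a pole on a coset $x+\frac12\BZ$, where $x=x_{s,l}$. Let $s\in i\in I_\iota$.
By Theorem~\ref{thm convergence}(a), all the $Y_j$ are regular and nonzero on this coset,
except for a simple zero of $Y_i$ at $x$ and a simple pole of $Y_i$ at $x+1$.

Let $u$ be near $x$, and consider the three consecutive steps $\bM_\iota(u)$, $\bM_{\iota'}(u+\frac12)$, $\bM_\iota(u+1)$.
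The first contains $L_i(Y_i(u),c_i(u))\,\se_i(1/Y_i(u))$. By~\eqref{commute}, a gauge transformation moves the singular
factor $\se_i(1/Y_i(u))$ through the second step and into the third. There it replaces $L_i(Y_i(u+1),c_i(u+1))$ by
$L_i(y,c_i(u+1))$, where
\begin{equation*}
  y=Y_i(u+1)+\frac{c_i(u+1)\prod_{j\sim i}Y_j(u+\frac12)}{Y_i(u)}=Y_i(u+1)\big(1+\rho_i(u+\tfrac12)\big).
\end{equation*}
This is regular at $u=x$ by the Bethe equation, and so is the remaining factor $\se_i(1/Y_i(u+1))$.
All the data of Lemma~\ref{lem steinberg} are now regular. Hence the $t_j$ are entire.

Next, $t_i(u)$ is a polynomial in the shifts of $Y_j^{\pm1}$ and $c_j$. We claim that it is homogeneous of degree $N_i$,
if $\deg Y_j:=N_j$ and $\deg c_j:=2N_j-\sum_{k\sim j}N_k$. For $\tau\in\BC^\times$, put
\begin{equation*}
  d_\iota:=\prod_{j\in I_\iota}\kappa_j(\tau^{N_j})\prod_{j\in I_{\iota'}}\kappa_j\big(\tau^{N_j-\sum_{k\sim j}N_k}\big).
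\end{equation*}
Rescaling all the arguments according to their degrees changes $\bL_\iota$ into $d_{\iota'}\bL_\iota d_\iota^{-1}$,
and $\bM_\iota$ into $d_{\iota'}\bM_\iota d_\iota^{-1}$, up to the same central factor. The claim follows from the
uniqueness in Lemma~\ref{lem steinberg}.

By~\eqref{mu} and~\eqref{estimate Y}, we get $t_i(u)=O(|u|^{N_i})$ on $\Omega$. So $t_i$ is a polynomial of degree at most $N_i$,
and its coefficient of $u^{N_i}$ does not depend on $a$. By Cauchy's formula on a contour in $\Omega$, its coefficients
are holomorphic in $(a,\fq)$, including at $\fq=0$, where $t_i=A_i$. The remaining claims follow, since the $a_s$ are distinct.
\end{proof}

\begin{Rem}
The passage from the $Y_i$ to the $t_i$ is the difference Miura transformation. For its comparison with
$q$-characters, which we do not use, see~\cite{z}.
\end{Rem}

\subsection{Monodromy coordinates}
\

Following Birkhoff~\cite{bi}, we normalize a solution at $u=-\infty$ and compare it with the behaviour at $u=+\infty$. Put
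\begin{equation*}
  \chi_i(u):=\fq_i^u\prod_{Z_i(m)=0}\frac{e^{\pi\ii u}}{\Gamma(\frac12+m-u)},\qquad
  \mathsf h_i(u):=(2\pi)^{-N_i/2}\,e^{(\pi\ii-1)N_iu}\,(-u)^{N_i(u+\frac12)-\sigma_i},
\end{equation*}
where roots are counted with multiplicity and the $\sigma_i$ are constants. Then $\chi_i(u)=c_i(u)\chi_i(u-1)$.

\begin{Def}\label{def normalized}
A solution of~\eqref{oper} is \emph{normalized} if it is a holomorphic $\hat G$-valued function on some left half-plane,
and if for some constants $\sigma_i$ the following holds for all $\iota$ and all $i\in I_\iota$.

\noindent
(a) $\det_i\Psi_\iota=\chi_i$.

\noindent
(b) As $\mathrm{Re}\,u\to-\infty$ along any horizontal line, the covector $\bv_i^*\Psi_\iota(u)/\mathsf h_i(u)$
grows at most polynomially, and $\Delta_i(\Psi_\iota(u))/\mathsf h_i(u)\to1$.
\end{Def}

The matrices $\bL_\iota$ have polynomial entries, so a normalized solution extends to an entire matrix function.
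For the oper of Theorem~\ref{thm oper}, consider the entire functions
\begin{equation}\label{def Q}
  Q_i^0(u):=\prod_{s\in i}\frac{e^{\pi\ii u}}{\Gamma(a_s-u)},\qquad
  Q_i(u):=Q_i^0(u)\prod_{s\in i}\prod_{l\geq0}\frac{u-x_{s,l}}{u-a_s-l}.
\end{equation}
They satisfy $Q_i^0(u)=A_i(u)Q_i^0(u-1)$ and $Q_i(u)=Y_i(u)Q_i(u-1)$. By Stirling's formula,
both are asymptotic to $\mathsf h_i(u)$ at $-\infty$, with $\sigma_i=\sum_{s\in i}a_s$.

\begin{Prop}\label{prop normalized}
The oper of Theorem~\ref{thm oper} has a normalized solution. It is unique up to left multiplication by an entire
$1$-periodic $U_-$-valued function. For $i\in I_\iota$, we have $\Delta_i(\Psi_\iota)=Q_i$, and
$\phi_i:=\tilde\Delta_i(\Psi_\iota)/\Delta_i(\Psi_\iota)$ satisfies
\begin{equation}\label{phi}
  \phi_i(u)-\phi_i(u-1)=\theta_i(u):=\frac{\chi_i(u)\prod_{j\sim i}Q_j(u-\frac12)}{Q_i(u)\,Q_i(u-1)}.
\end{equation}
\end{Prop}

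\begin{proof}
On a left half-plane, $\gamma_\iota^{\pm1}$ are holomorphic and of polynomial growth.
By~\eqref{gauge}, solutions of~\eqref{oper} correspond to solutions $\Phi_\iota=\Psi_\iota\gamma_\iota$ of
\begin{equation}\label{miura}
  \Phi_\iota(u)=\Phi_{\iota'}(u-\tfrac12)\,\bM_\iota(u).
\end{equation}
We look for a solution with values in $U_-\hat T$. Its $\hat T$-part can be taken to satisfy
$\Delta_i(\Phi_\iota)=Q_i$ and $\det_i\Phi_\iota=\chi_i$ for $i\in I_\iota$.
The $U_-$-part is then found by induction on the height of roots. Each step requires a holomorphic solution of
$f(u)-f(u-1)=g(u)$ on a left half-plane. It exists because $H^1(\BC/\BZ,\mathcal O)=0$.
Since $\bv_i^*\Phi_\iota=Q_i\bv_i^*$, the resulting $\Psi$ is normalized.

For $g\in U_-\hat T$, the coefficient of $f_i\bv_i$ in $gf_i\bv_i$ is $\det_i(g)\prod_{j\sim i}\Delta_j(g)/\Delta_i(g)$.
Moreover, $\bM_\iota\bv_i=Y_i\bv_i+c_if_i\bv_i$ and $\bM_{\iota'}\bv_i=\gamma_\iota\bv_i=\bv_i$.
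These identities give~\eqref{phi}.

Let $\Psi'$ be another normalized solution, and consider the covector $\bv_i^*\Psi'_\iota\gamma_\iota$ on a coset
of $\BZ$, far to the left. Choose a minimal weight $\omega_i-\sum_j\beta_j\alpha_j$ in which it has a nonzero component.
As~\eqref{miura} is triangular, the step $u-1\mapsto u$ multiplies this component by a scalar.
By~\eqref{mu} and~\eqref{estimate Y}, this scalar is $Y_i(u)\prod_jO(\fq_j)^{\beta_j}$. If $\beta\neq0$, the component
divided by $Q_i$ grows exponentially as $u\to-\infty$, contrary to Definition~\ref{def normalized}(b).

So the covector is a periodic multiple of $Q_i\bv_i^*$. The limit condition in Definition~\ref{def normalized}(b)
forces this multiple to be $1$, and the constants $\sigma_i$ to agree. Hence the periodic function $\Psi'_0\Psi_0^{-1}$ fixes
every $\bv_i^*$ and has trivial $\det_i$. It therefore takes values in $U_-$.
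\end{proof}

The \emph{monodromy functions} of the oper are
\begin{equation}\label{def F}
  F_i(u):=\lim_{K\to+\infty}\phi_i(u+K).
\end{equation}
They are coordinates of the flag selected by the equation at $+\infty$, in a basis normalized at $-\infty$.
We show below that the limit exists. A different normalized solution changes $F_i$ by an entire periodic function,
so the polar parts of the $F_i$ depend only on the oper.

When the poles of $F_i$ are simple and lie at $a_s+\BZ$ for $s\in i$, we define $b_s$ by
\begin{equation}\label{def b}
  \Res_{u=a_s}F_i(u)=(-\ii)^{\sum_{j\sim i}N_j}\,
  \frac{\prod_{s':\,s\to s'}\pi^{-1}\cos\pi(a_s-a_{s'})}{\prod_{s'\in i,\,s'\neq s}\pi^{-1}\sin\pi(a_s-a_{s'})}\cdot b_s.
\end{equation}
We call $(a_s,b_s)$ the \emph{monodromy coordinates}.

\begin{Rem}\label{rem trig}
Take $\fg=\mathfrak{sl}_n$ with arrows $i\to i+1$. Consider the Gauss coordinate $f_{i+1,i}(z)$ of the trigonometric
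Lax matrix of~\cite[\S3.4.1]{fpt}, in the classical limit and at $z=(-1)^ie^{2\pi\ii u}$.
It has the polar part~\eqref{def b} if its Darboux coordinates are
\begin{equation*}
  \mathsf w_s=(-1)^ie^{2\pi\ii a_s},\qquad
  D_s=\mathrm{const}\cdot b_s\,e^{\pi\ii(\sigma_i+(N_{i+1}-N_i)a_s)}\qquad(s\in i).
\end{equation*}
The exponent in $D_s$ is the gradient of a quadratic form in $a$. Thus $\sum_s da_s\wedge d\log b_s$ is
proportional to the symplectic form $\sum_sd\log\mathsf w_s\wedge d\log D_s$.
\end{Rem}

\subsection{The generating function of opers}
\

Let $\varpi$ be a primitive of $\log\Gamma$. The perturbative superpotential is
\begin{multline*}
  \Wp:=\sum_i\sum_{s\in i}\Big(-\frac{a_s^2}{2}(\log\fq_i-\pi\ii\mu_i)-\sum_{Z_i(m)=0}\varpi(\tfrac12+m-a_s)\Big)+\\
  \sum_i\sum_{s,s'\in i}^{s\neq s'}\varpi(1+a_s-a_{s'})-\sum_{s\to s'}\varpi(\tfrac12+a_s-a_{s'}).
\end{multline*}
We set $W:=\Wp+\Wi$. The main result of this paper is:

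\begin{Thm}\label{thm NRS}
For the oper of Theorem~\ref{thm oper}, the limits~\eqref{def F} exist and are meromorphic.
The poles of $F_i$ are simple and lie exactly at $a_s+\BZ$, $s\in i$. We have
\begin{equation*}
  b_s=\exp\left(-\partial W/\partial a_s\right)\qquad\mathit{for\ all}\ s\in S.
\end{equation*}
In particular, the monodromy coordinates of these opers form a Lagrangian submanifold with generating function $W$.
\end{Thm}

\begin{proof}
We have $\theta_i(u+1)/\theta_i(u)=\rho_i(u+\frac12)$, and $|\rho_i|\leq\frac12$ on $\Omega$ for small $\fq$.
By~\eqref{phi}, the limit~\eqref{def F} exists locally uniformly on $\Omega$, and it is periodic.
The function $\phi_i$ is an entire function divided by $Q_i$, so its poles are at most simple and lie among the
$x_{s,l}$, $s\in i$. In the disc around $a_s$, the only possible pole of $\phi_i(u+K)$ is $x_{s,K}-K$, which tends to $a_s$.
We apply the maximum principle in each removed disc, after multiplying by $u-x_{s,K}+K$ where needed.
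It shows that $F_i$ is meromorphic, with at most simple poles at $a_s+\BZ$, $s\in i$, and that
\begin{equation*}
  \Res_{u=a_s}F_i=\lim_{K\to\infty}r_K,\qquad r_K:=\Res_{u=x_{s,K}}\phi_i.
\end{equation*}

The point $x_{s,K}-1$ is not a zero of $Q_i$. Hence~\eqref{phi} gives
\begin{equation*}
  r_K=\frac{\chi_i(x_{s,K})\prod_{j\sim i}Q_j(x_{s,K}-\frac12)}{Q_i'(x_{s,K})\,Q_i(x_{s,K}-1)}.
\end{equation*}
Let $K\to\infty$. The differences $x_{s,l}-a_s-l$ decay exponentially in $l$. So the infinite products in~\eqref{def Q} tend to $1$
at the points in this formula, once the factor with the nearest zero is removed. For the same reason,
we may replace $x_{s,K}$ by $a_s+K$ in the Gamma factors, whose logarithmic derivatives are $O(\log K)$.
Since $x_{s,K}-1-x_{s,K-1}=-\xi^*_{s,K}$, we get
\begin{equation*}
  r_K\sim\frac{\vartheta_{s,K}}{\xi^*_{s,K}}\cdot R_K,\qquad
  R_K:=\frac{\chi_i(a_s+K)\prod_{j\sim i}Q^0_j(a_s+K-\frac12)}
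            {-\vartheta_{s,K}\,(Q_i^0)'(a_s+K)\,(Q_i^0)'(a_s+K-1)}.
\end{equation*}

For $K\geq1$, formula~\eqref{def B} gives
\begin{equation*}
  \frac{\vartheta_{s,K+1}}{\vartheta_{s,K}}=
  \frac{\fq_iZ_i(a_s+K+\frac12)\prod_{j\sim i}A_j(a_s+K+\frac12)}{A_i(a_s+K)\,A_i(a_s+K+1)}.
\end{equation*}
Together with the difference equations for $\chi_i$ and $Q_j^0$, this shows that $R_K$ does not depend on $K$.
To compute $R_1$, we use $(Q_i^0)'(a_s)=A_i'(a_s)Q_i^0(a_s-1)$ and
\begin{equation*}
  \vartheta_{s,1}=-\frac{\fq_iZ_i(a_s+\frac12)\prod_{j\sim i}A_j(a_s+\frac12)}{A_i'(a_s)\,A_i(a_s+1)}.
\end{equation*}
The result is
\begin{align*}
  R_1&=\frac{\chi_i(a_s)\prod_{j\sim i}Q_j^0(a_s-\frac12)}{(Q_i^0)'(a_s)\,Q_i^0(a_s-1)}\\
  &=(-1)^{N_i-1}(-\ii)^{\sum_{j\sim i}N_j}\,e^{-\pi\ii\mu_ia_s}\fq_i^{a_s}\,
  \frac{\prod_{s'\in i,\,s'\neq s}\Gamma(a_{s'}-a_s)\,\Gamma(1+a_{s'}-a_s)}
       {\prod_{Z_i(m)=0}\Gamma(\frac12+m-a_s)\prod_{s'\sim s}\Gamma(\frac12+a_{s'}-a_s)}.
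\end{align*}
Apply the reflection formula to each $\Gamma(a_{s'}-a_s)$, and to each $\Gamma(\frac12+a_{s'}-a_s)$ with $s\to s'$.
This turns $R_1$ into the prefactor in~\eqref{def b} times $\exp(-\partial\Wp/\partial a_s)$.
Finally, $\vartheta_{s,K}/\xi^*_{s,K}\to\exp(-\partial\Wi/\partial a_s)$ by Proposition~\ref{prop long}.
In particular, the residue is nonzero.

This completes our proof of Theorem~\ref{thm NRS}.
\end{proof}

\begin{Cor}
The Nekrasov-Shatashvili equations $\exp(\partial W/\partial a_s)=1$ hold if and only if
the monodromy of the oper satisfies $b_s=1$ for all $s\in S$.
\end{Cor}


\section{The spectrum of rational Lax matrices}\label{sec lax}

\subsection{Transfer matrices and their eigenvalues}
\

Let $\fg=\mathfrak{sl}_n$. Let $T(z)=T_D(z)$ be the rational Lax matrix of~\cite[\S2.4]{fpt}, normalized by $Z_0=1$.
We denote the integers $a_i$ and the polynomials $Z_i$ of~\emph{loc.cit.}\ by $N_i$ and $Z_i^D$, and we put
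$Z_i(u):=Z_i^D(u+\frac{i+1}{2})$. The dominance of $D|_\infty$ is then condition~\eqref{mu},
and every gauge theory of type $A_{n-1}$ satisfying~\eqref{mu} arises in this way.

The entries of $T(z)$ lie in an algebra $\CA$ of difference operators in $p_s,e^{\pm q_s}$ $(s\in S)$,
with $[p_s,e^{q_s}]=e^{q_s}$. Denote the quantum minors of $T(z)$ by
\begin{equation*}
  t^J_{J'}(z):=\sum_{\sigma\in S_k}\mathrm{sgn}(\sigma)\,t_{j_1,j'_{\sigma(1)}}(z+k-1)\cdots t_{j_k,j'_{\sigma(k)}}(z).
\end{equation*}
We use the following facts from~\cite[\S\S2.4.1--2.4.3]{fpt}.

\smallskip
\noindent
(F1) $T(z)$ is polynomial in $z$ and satisfies the RTT relation with $R(z)=z+P$.
Each of its entries shifts each $p_s$ by at most $1$.

\noindent
(F2) The leading principal minors are
\begin{equation*}
  t^{1\ldots k}_{1\ldots k}(z)=\Xi_k(z)\prod_{s\in k}(z+k-1-p_s),\qquad
  \Xi_k(z):=\prod_{1\leq l<i\leq k}Z^D_l(z+i-1).
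\end{equation*}
This is the factorization of the quantum determinant, applied to the upper left block.

\noindent
(F3) Let $D'$ be obtained from $D$ by moving a root $x$ of $Z^D_i$ to $\infty$. Then
\begin{equation*}
  T_{D'}(z)=\lim_{x\to\infty}T_D(z)\cdot\mathrm{diag}\big(1^i,(-x^{-1})^{n-i}\big).
\end{equation*}

Take the twist $\zeta=\mathrm{diag}(\zeta_1,\ldots,\zeta_n)$ with $\zeta_1=1$ and $\zeta_{i+1}=\fq_i\zeta_i$.
The transfer matrices
\begin{equation*}
  \st_k(z):=(\zeta_1\cdots\zeta_k)^{-1}\sum_{|J|=k}\Big(\prod_{j\in J}\zeta_j\Big)\,t^J_J(z)\qquad(1\leq k\leq n)
\end{equation*}
commute by the RTT relation~\cite[\S1.14]{m}. They are polynomials in $\fq$, and at $\fq=0$ they reduce to the minors in (F2).

Let $\mathsf V_a$ be the $\CA$-module with basis $|\bn\rangle$, $\bn\in\BZ^S$, on which $p_s$ acts by
$a_s+\bn_s+i/2$ for $s\in i$, and $e^{q_s}$ increases $\bn_s$ by $1$.
By non-resonance, the $\st_k|_{\fq=0}$ have distinct joint eigenvalues on this basis.
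Choose a linear combination of their coefficients that separates $|0\rangle$ from all other basis vectors.
Ordinary perturbation theory for this combination gives a unique joint eigenvector
\begin{equation*}
  \psi\in\mathsf V_a[[\fq]],\qquad\psi=|0\rangle+O(\fq),
\end{equation*}
in which the coefficient of $|0\rangle$ is $1$. The other basis vectors correspond to integer shifts of $a$.

On the gauge theory side, put $Y_0=Y_n=1$ and
\begin{equation}\label{def tau}
\begin{split}
  &\Lambda_j(z):=\zeta_j\,\frac{Y_j(z-\frac j2)}{Y_{j-1}(z-\frac{j+1}{2})}\prod_{l<j}Z_l^D(z),\\
  &\tau_k(z):=(\zeta_1\cdots\zeta_k)^{-1}\sum_{j_1<\cdots<j_k}\Lambda_{j_1}(z)\Lambda_{j_2}(z+1)\cdots\Lambda_{j_k}(z+k-1).
\end{split}
\end{equation}
These are the fundamental $q$-characters of~\cite{nps}, evaluated at the limit shape.

\begin{Thm}\label{thm spectrum}
We have $\st_k(z)\psi=\tau_k(z)\psi$ for $1\leq k\leq n$.
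In particular, the perturbative eigenvalues converge for small $\fq$.
\end{Thm}

\begin{Rem}
Formulas~\eqref{def Y} and~\eqref{matone} give
$Y_i(u)=A_i(u)\big(1+u^{-2}\,\fq_i\partial_{\fq_i}\Wi+O(u^{-3})\big)$.
Hence the eigenvalues of the quadratic Hamiltonians are explicit affine functions of the $\fq_i\partial_{\fq_i}W$.
This is the Yang-Yang property predicted in~\cite{ns}.
\end{Rem}

\subsection{Reduction to the conformal case}\label{ssec reduction}
\

In the limit (F3), the diagonal factor is absorbed by the substitution $\fq_i\mapsto-\fq_i/x$.
Under this substitution, $\fq_i\,(z-x)\to\fq_i$. The limit shape depends on $\fq_i$ and $Z_i$ only through their product,
so the Taylor coefficients of the $\tau_k$ converge to those for $D'$. The Taylor coefficients of the
eigenvalues converge as well. Indeed, each is a rational function of finitely many matrix entries, with denominators
that are differences of eigenvalues at $\fq=0$.

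We may therefore assume that all $\mu_i=0$. Then $T(z)=z^{N_1}(1+O(z^{-1}))$. The case $k=n$ follows from (F2).

\begin{Lem}\label{lem degree}
Both $\st_k(z)/\Xi_k(z)$ and $\tau_k(z)/\Xi_k(z)$ are polynomials in $z$ of degree $N_k$,
with the same scalar leading coefficient.
\end{Lem}

\begin{proof}
The subleading coefficients of $T(z)$ act on the $k\times k$ quantum minors by commutators, as $\mathfrak{gl}_n$ acts on
$\Lambda^k\BC^n\otimes(\Lambda^k\BC^n)^*$. This module is generated by the product of a highest and a lowest weight vector.
So all the minors are divisible by $\Xi_k$, since the one in (F2) is.

Next, $\Lambda_{i+1}(z)/\Lambda_i(z)=\rho_i(z-\frac{i+1}{2})$. So $\tau_k/\Xi_k$ can only have poles coming from the $Y_i^{\pm1}$.
A term of~\eqref{def tau} depends on $Y_i$ only if it contains exactly one of the indices $i,i+1$.
Such terms come in pairs. In the sum of a pair, $Y_i$ enters through an expression $Y_i(u+\frac12)(1+\rho_i(u))$.
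The poles therefore cancel, by Theorem~\ref{thm convergence}. By~\eqref{estimate Y}, $\tau_k/\Xi_k$ is a polynomial of degree $N_k$.
In both cases the leading coefficient is $(\zeta_1\cdots\zeta_k)^{-1}\sum_{|J|=k}\prod_{j\in J}\zeta_j$.
\end{proof}

\subsection{Long rectangles}
\

Fix $k<n$. Let $X(z)$ be the matrix of $k\times k$ quantum minors, acting on $V=\Lambda^k\BC^n$.
Let $\Pi$ be the equivariant projector of $V^{\otimes K}$ onto its Cartan component $V_{K\omega_k}$.
We recall two standard results of the fusion procedure~\cite{ch,br}, see also~\cite[Chapter 6]{m}. First,
\begin{equation}\label{fusion}
  X_1(z)X_2(z+1)\cdots X_K(z+K-1)\,\Pi=\Pi\,X_K(z+K-1)\cdots X_2(z+1)X_1(z).
\end{equation}
Second, multiply~\eqref{fusion} by $(\zeta_1\cdots\zeta_k)^{-K}\zeta^{\otimes K}$ and take the trace. The result is $H_K[\st](z)$, where
\begin{equation*}
  H_K[\st](z):=(\zeta_1\cdots\zeta_k)^{-K}
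  \det\Big(\zeta_1\cdots\zeta_{k-\alpha+\beta}\cdot\st_{k-\alpha+\beta}(z+K-\beta)\Big)_{\alpha,\beta=1}^K.
\end{equation*}
Here $\st_0=1$, and $\st_j=0$ for $j\notin[0,n]$. This is a polynomial in $\fq$ and the shifts of the $\st_j$.
Every permutation other than the identity contributes a positive power of $\fq$, so that
\begin{equation}\label{H leading}
  H_K[\st](z)\equiv\prod_{l=0}^{K-1}\st_k(z+l)\pmod{\fq}.
\end{equation}
For $s\in k$, let $z_s:=a_s+1-k/2$. It is a zero of $\tau_k|_{\fq=0}=\Xi_k(z)A_k(z+\frac k2-1)$.

\begin{Lem}\label{lem rectangle}
Fix $d\geq0$ and $s\in k$, and let $K$ be even and sufficiently large. Then, modulo terms of degree $>d$ in $\fq$:

\noindent
(a) $H_K[\st](z_s-K/2)\,\psi\equiv0$;

\noindent
(b) $H_K[\tau](z_s-K/2)\equiv0$.
\end{Lem}

\begin{proof}
(a) Call the height of $K\omega_k-\nu$ the \emph{depth} of a weight $\nu$. In the trace, a weight space contributes
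a monomial in $\fq$ whose degree is its depth. So it suffices to treat the matrix entries of~\eqref{fusion}
between a covector and a vector of $V_{K\omega_k}$, both of depth at most $d$.

A pure tensor of weight vectors of depth at most $d$ has at most $d$ factors different from the highest vector $\bv$.
Since $V_{K\omega_k}$ consists of symmetric tensors, we may take the covector to be $\eta\otimes(\bv^*)^{\otimes(K-d)}$.
The vector is a sum of terms $w'\otimes w''$, with $w''\in V_{(K-d)\omega_k}$ of depth at most $d$.
By symmetry again, $w''=\Pi(w'''\otimes\bv^{\otimes(K-2d)})$ for some $w'''\in V^{\otimes d}$.
Now apply~\eqref{fusion} to the last $K-d$ factors. The matrix entry becomes a linear combination of products
\begin{equation*}
  X'\cdot\prod_{l=2d}^{K-1}t^{1\ldots k}_{1\ldots k}(z+l)\cdot X'',
\end{equation*}
where each of $X'$ and $X''$ is a product of $d$ quantum minors.

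Modulo terms of degree $>d$, the vector $\psi$ is a finite combination of basis vectors.
By (F1), $X''\psi$ involves only vectors $|\bn\rangle$ with $\bn$ bounded independently of $K$.
At $z=z_s-K/2$, the factor with $l=K/2+\bn_s$ kills $|\bn\rangle$, by (F2). For large $K$, this factor occurs in the product.

(b) We regard all functions as power series in $\fq$ with coefficients rational in $z$.
By the Lindstr\"om-Gessel-Viennot lemma,
\begin{equation*}
  H_K[\tau](z)=(\zeta_1\cdots\zeta_k)^{-K}\sum_{\mathcal T}\ \prod_{\alpha=1}^k\prod_{\beta=1}^K
  \Lambda_{\mathcal T(\alpha,\beta)}(z+K-1+\alpha-\beta),
\end{equation*}
where $\mathcal T$ runs over the semistandard tableaux with $k$ rows, $K$ columns and entries at most $n$.
Put $u:=z+k/2-1$ and $R:=Q_k/Q_k^0$. The minimal tableau contributes
\begin{equation*}
  \prod_{l=0}^{K-1}\Xi_k(z+l)Y_k(u+l)=\frac{R(u+K-1)}{R(u-1)}\prod_{l=0}^{K-1}\Xi_k(z+l)A_k(u+l).
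\end{equation*}
A tableau of degree at most $d$ differs from the minimal one only in its last $d$ columns.
Its contribution is the above expression times a product of functions $\rho_j$, taken at points within a bounded distance of $z$.

Up to degree $d$, the Taylor coefficients of $R^{\pm1}$ and $\rho_j$ have poles in a finite set that does not depend on $K$,
because $\xi^*_{s',l}=O(\fq^l)$. So for large $K$, all these factors are regular at $z=z_s-K/2$.
The factor $A_k(u+K/2)$ vanishes there.
\end{proof}

\subsection{Proof of Theorem~\ref{thm spectrum}}
\

Let $\tau'_j(z)$ be the eigenvalue of $\st_j(z)$ on $\psi$. By (F2), $\tau'_j$ and $\tau_j$ agree at $\fq=0$.
Denote this common value by $\tau^0_j$. Assume that $\tau'_j$ and $\tau_j$ agree in all degrees less than $d$, for all $j$.
Let $\delta_j(z)$ be the part of degree $d$ of $\tau'_j-\tau_j$. By~\eqref{H leading}, the part of degree $d$ of
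$H_K[\tau']-H_K[\tau]$ is
\begin{equation*}
  \sum_{l=0}^{K-1}\delta_k(z+l)\prod_{l'\neq l}\tau^0_k(z+l').
\end{equation*}
By Lemma~\ref{lem rectangle}, it vanishes at $z=z_s-K/2$ for $s\in k$ and large even $K$.

By non-resonance, $z_s$ is the only zero of $\tau^0_k$ in $z_s+\BZ$. So only the term $l=K/2$ survives,
and we get $\delta_k(z_s)=0$. Thus $\delta_k/\Xi_k$ has $N_k$ distinct zeros. By Lemma~\ref{lem degree},
it is a polynomial of degree less than $N_k$. Hence $\delta_k=0$, and the induction on $d$ continues.

This completes our proof of Theorem~\ref{thm spectrum}.


\end{document}
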